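\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ww}{\mathfrak w}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Lightning approximation with shared poles]{Exact convergence rates of multivariate rational approximation for isolated branch singularities: shared poles and Seshadri constants}
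\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the error $E_n$ of best uniform approximation by rational functions of total degree $n$ in $d\ge2$ real variables, for functions with finitely many branch points such as $\sum_{j=1}^s|x-w_j|^\alpha$. In one variable each branch point needs its own cluster of poles. We show that in several variables one hypersurface of poles can serve all the points, and that the saving is measured by their Seshadri constant $\eps$. For every configuration in every dimension, $n^{-1/2}\log(1/E_n)$ lies asymptotically between $\pi\sqrt{\alpha\eps}$ and $8\pi\sqrt{\alpha\eps}$. In the plane the factor $8$ can be replaced by $\sqrt2$, which is optimal. The value $\pi\sqrt{\alpha\eps}$ is attained by a lightning scheme with preassigned poles, and it is exact whenever $\eps$ is maximal. Combined with the recent proof of Nagata's conjecture, this gives $E_n=\exp\big(-(\pi+o(1))s^{-1/4}\sqrt{\alpha n}\big)$ for almost every choice of $s\ge9$ points in the plane. Corner singularities with unequal exponents are also treated, and the results are applied to conformal mappings of polygons.
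\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Conformal mappings and solutions of elliptic problems on corner domains are typically analytic except at finitely many points, where they behave like fractional powers of the distance \cite{Lehman,Wasow}. Polynomials approximate such functions only at an algebraic rate. The lightning schemes of Gopal and Trefethen \cite{GT} use rational functions whose poles cluster exponentially at the singular points, and they converge root-exponentially.

This phenomenon was discovered by Newman \cite{Newman} for $|x|$. After work of Vyacheslavov \cite{Vya}, Ganelius \cite{Gan} and others, Stahl \cite{Stahl} proved that the best rational approximations of degree $n$ to $|x|^\alpha$ on $[-1,1]$ and to $x^\alpha$ on $[0,1]$ have errors asymptotic to
\begin{equation}\label{eq:stahl}
4^{1+\alpha/2}\Big|\sin\frac{\alpha\pi}2\Big|\,e^{-\pi\sqrt{\alpha n}}
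\qquad\text{and}\qquad
4^{1+\alpha}|\sin\alpha\pi|\,e^{-2\pi\sqrt{\alpha n}},
\end{equation}
respectively. For the lightning plus polynomial scheme (LP)
\begin{equation}\label{eq:LP}
r_N(z)=\sum_{j=0}^{N_1}\frac{a_j}{z-p_j}+\sum_{j=0}^{N_2}b_jz^j,\qquad N=N_1+N_2+1,\quad N_2=\OO(\sqrt{N_1}),
\end{equation}
explicit rates on sectors were obtained by Xiang, Wu and Yang. The following is a special case of their result.

\begin{theorem}[{\cite[Theorem 1.2]{XWY}}]\label{thm:XWY}
Let $\alpha>0$, $0\le\varphi<2$, and let $g$ be analytic near the sector $\{|z|\le1,\ |\arg z|\le\varphi\pi/2\}$. With $p_j=-\exp(-\sigma j/\sqrt{N_1})$ and $\sigma=\pi\sqrt{(2-\varphi)/\alpha}$, there are LPs that approximate $g(z)z^\alpha$ on this sector with error $\OO\big(e^{-\pi\sqrt{(2-\varphi)\alpha N}}\big)$.
\end{theorem}

Tapering the poles \cite{TNW} multiplies the exponent by $\sqrt2$. This was conjectured by Herremans, Huybrechs and Trefethen \cite{HHT} and proved in \cite{XXYZ}; see also \cite{XZ}. In all these schemes each singular point receives its own cluster. In one variable this cannot be avoided, since a pole is close to at most one of the points. The degrees therefore add, and $s$ singularities of the same type divide the exponent by $\sqrt s$.

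Much less is known for rational functions of several variables. DeVore and Yu \cite{DY} obtained algebraic rates for smoothness classes. Boull\'e, Herremans and Huybrechs \cite{BHH} introduced multivariate lightning schemes with clustered curves of poles. They proved root-exponential convergence, with an unspecified constant, for a singularity along an edge of a square, and observed it numerically for a point singularity. To our knowledge, the dependence of the optimal rate on the number and position of the singular points has not been determined. We show here that the degrees do not add, and that the rate is governed by a classical invariant of algebraic geometry.

Throughout, $d\ge2$ and $K\subset\R^d$ is compact. For $f\in C(K)$ let $E_n(f)$ be the infimum of $\|f-P/Q\|_{C(K)}$ over complex polynomials $P,Q$ in $x_1,\dots,x_d$ of total degree at most $n$, with $Q\ne0$ on $K$. Put
\[
\lambda_-(f)=\liminf_{n\to\infty}\frac{\log(1/E_n(f))}{\sqrt n},\qquad
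\lambda_+(f)=\limsup_{n\to\infty}\frac{\log(1/E_n(f))}{\sqrt n}.
\]
We always assume that $f$ is continuous on $K$ and analytic in a neighborhood of $K\setminus W$, where $W=\{w_1,\dots,w_s\}\subset K$. We say that $f$ has \emph{cone points of order} $\alpha>0$, $\alpha\notin2\N$, if $W$ lies in the interior of $K$ and
\begin{equation}\label{eq:cone}
f=A_j+g_j\,h_j^{\alpha/2}\qquad\text{near }w_j .
\end{equation}
Here $A_j,g_j,h_j$ are analytic, $g_j(w_j)\ne0$, and $h_j$ is real with a nondegenerate minimum $h_j(w_j)=0$. The prototype is $\sum_j|x-w_j|^\alpha$.

For positive weights $m=(m_1,\dots,m_s)$, the \emph{Seshadri constant} of $W$ \cite{Dem92,Laz} is
\begin{equation}\label{eq:sesh}
\eps(W,m)=\inf_{\CC}\frac{\deg\CC}{\sum_jm_j\mult_{w_j}\CC},
\end{equation}
where $\CC$ runs over the irreducible algebraic curves in $\C^d$ that meet $W$. We write $\eps(W)$ when all $m_j=1$. One always has $1/s\le\eps(W)\le s^{-1/d}$. A curve is called real if it is invariant under complex conjugation.

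\begin{theorem}\label{thm:main}
Let $f$ have cone points of order $\alpha$ at $W$. Then, in every dimension,
\begin{equation}\label{eq:main}
\pi\sqrt{\alpha\,\eps(W)}\le\lambda_-(f)\le\lambda_+(f)\le8\pi\sqrt{\alpha\,\eps(W)} .
\end{equation}
For $d=2$ the factor $8$ can be replaced by $\sqrt2$, and by no smaller number. Moreover,
\begin{equation}\label{eq:exact}
E_n(f)=\exp\Big(-(\pi+o(1))\sqrt{\alpha\,\eps(W)\,n}\Big)
\end{equation}
in each of the following cases:
\begin{itemize}
\item[(a)] $\eps(W)=s^{-1/d}$;
\item[(b)] the infimum defining $\eps(W)$ is attained by a real curve with no singular point in $W$.
\end{itemize}
\end{theorem}

Case (b) covers $s$ points on a line, where $\eps=1/s$ and nothing is gained over one variable. It also covers $s\ge4$ points on a circle in the plane, where $\eps=2/s$. That case (a) holds for very general points in the plane is Nagata's conjecture \cite{Nag}, of which a proof was recently given by OpenAI \cite{OAI}; see also \cite{Ito,Tev}.

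\begin{corollary}\label{cor:generic}
Suppose that $d=2$ and $s\ge9$, or that $s$ is the $d$th power of an integer. Then for Lebesgue almost every $W\in(\R^d)^s$, every $f$ with cone points of order $\alpha$ at $W$ satisfies
\[
E_n(f)=\exp\Big(-(\pi+o(1))\,s^{-1/(2d)}\sqrt{\alpha n}\Big).
\]
\end{corollary}

Thus the degree needed for a given accuracy is $s^{1/d}$ times that needed for a single point, whereas separate clusters need $s$ times as much.

Theorem \ref{thm:main} rests on a more general statement, which allows corners of $K$ and unequal exponents. Suppose that $K$ coincides near $w_j$ with a cone $\{w_j+r\omega: r\ge0,\ \omega\in\Theta_j\}$, where $\Theta_j$ is a nonempty compact subset of the unit sphere. Put $\kappa_j=1$ if $\Theta_j$ lies in an open hemisphere, as at a convex corner, and $\kappa_j=2$ otherwise. Given $\alpha_j>0$, consider the following conditions for all $j$.
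\begin{itemize}
\item[(A)] For small $r>0$ and $\omega\in\Theta_j$ we have $f(w_j+r\omega)=A_j(w_j+r\omega)+F_j(r,\omega)$, where $A_j$ is analytic near $w_j$. The function $F_j$ is holomorphic for $0<|r|<r_0$, $|\arg r|<3\pi$ (on the Riemann surface of the logarithm) and $\omega$ in a neighborhood of $\Theta_j$ in $\C^d$. There it is uniformly $\OO(|r|^\beta)$ for each $\beta<\alpha_j$.
\item[(B)] There is a nonempty open subset $U_j\subset\Theta_j$ of the sphere, with $U_j=-U_j$ if $\kappa_j=2$, such that for each $\omega\in U_j$ the jump
\[
F_j(te^{i\pi},\omega)-F_j(te^{-i\pi},\omega)\quad(\kappa_j=1),\qquad
F_j(te^{i\pi/2},\omega)-F_j(te^{-i\pi/2},-\omega)\quad(\kappa_j=2)
\]
is asymptotic to $c\,t^{\alpha_j}|\log t|^b$ as $t\to0^+$, for some $c\ne0$ and $b\ge0$.
\end{itemize}
Both conditions hold for \eqref{eq:cone}. They also hold at a vertex $0$ of a polygon for the real parts of the prototypes $g(z)z^\alpha$ and $g(z)z^\alpha\log z$ of \cite{XWY}, if $g(0)\ne0$ and $\alpha\notin\N$. Finally, the \emph{Waldschmidt constant} \cite{Wald} is
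\[
\ww(W,m)=\inf\big\{\deg G/k:\ k>0,\ G\not\equiv0\text{ a polynomial},\ \ord_{w_j}G\ge km_j\text{ for all }j\big\}.
\]

\begin{theorem}\label{thm:general}
Let $m_j=\kappa_j^2/(4\alpha_j)$. If \textup{(A)} holds, then $\lambda_-(f)\ge\pi\sqrt{\eps(W,m)}$. If \textup{(B)} holds as well, then $\lambda_+(f)\le\pi/\sqrt{\ww(W,m)}$.
\end{theorem}

For $s=1$ the two bounds agree and give the two exponents in \eqref{eq:stahl}.

Section \ref{sec:2} derives an integral representation and a tapered quadrature rule in one variable. Section \ref{sec:3} constructs multivariate LPs and merges their clusters into shared hypersurfaces of poles. Section \ref{sec:4} counts the poles that any good approximant must have near a branch point, and Section \ref{sec:5} converts this count into lower bounds for the degree. The results above are proved in Section \ref{sec:6} and applied to conformal mappings in Section \ref{sec:7}. The preprint \cite{OAI} is used only for nonsquare $s$ in Corollary \ref{cor:generic} and Theorem \ref{thm:conf}(i).

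The target accuracy is always written $e^{-L}$ with $L$ large. The letters $c,C$ denote positive constants independent of $L$ and $n$.

\section{Integral representations and quadrature errors}\label{sec:2}

As in \cite{Stenger,HHT,XWY}, the poles will be the nodes of a trapezoidal rule in a logarithmic variable. We taper the rule by changing its step from block to block.

\begin{lemma}\label{lem:quad}
Let $a>0$. For large $L$ there are nodes $v_i>0$ and weights $c_i\in[0,1]$ with the following properties. There are at most $(1+o(1))L^2/(4\pi^2a)$ nodes. Every unit interval contains at most $CL$ of them, with $C$ absolute. Finally,
\[
\int_0^\infty g(v)\dd v=\sum_ic_ig(v_i)+\OO(L^2e^{-L})
\]
uniformly for all $g$ that are holomorphic in $\{\Re v>-1,\ |\Im v|<\pi\}$ and satisfy $|g(v)|\le e^{-a\Re v}/\cos(\Im v/2)$ there.
\end{lemma}

\begin{proof}
Put $\Delta=\lceil L^{3/4}\rceil$, $b=\lceil\sqrt L\rceil$, $y=\pi-1/L$ and $l_*=\lfloor L/(a\Delta)\rfloor$. Split $\R$ into $I_0=(-\infty,\Delta]$, the blocks $I_l=[l\Delta,(l+1)\Delta]$ for $1\le l\le l_*$, and $I_\infty=[(l_*+1)\Delta,\infty)$. The entire functions $\chi_l(v)=\pi^{-1/2}\int_{I_l}e^{-(v-x)^2}\dd x$ sum to $1$, lie in $[0,1]$ on $\R$, and satisfy
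\[
|\chi_l(v)|\le e^{\pi^2}\exp\big(-\dist(\Re v,I_l)^2\big),\qquad|\Im v|\le\pi .
\]
Since $I_\infty\subset[L/a,\infty)$, the integral of $g\chi_\infty$ is $\OO(e^{-L})$. The integral of $g\chi_0$ may be truncated to $[0,\Delta+b]$ with the same error. On each unit interval there we apply the Gauss--Legendre rule with $\OO(L)$ nodes and error $\OO(e^{-L})$. This uses $\OO(L^{7/4})$ nodes.

For $1\le l\le l_*$ define the step $h_l$ by $1/h_l=1+(L-al\Delta)/(2\pi y)$. Let $[x_0,x_1]$ be the smallest interval with endpoints in $h_l(\mathbb Z+\frac12)$ that contains the $b$-neighborhood of $I_l$. Outside it $g\chi_l$ has integral $\OO(e^{-L})$. By the residue theorem,
\[
h_l\sum_{x_0<kh_l<x_1}(g\chi_l)(kh_l)-\int_{x_0}^{x_1}g\chi_l\dd v=\sum_\pm\int_{\gamma_\pm}\frac{g\chi_l\dd v}{e^{\mp2\pi iv/h_l}-1},
\]
where $\gamma_\pm$ is the polygonal path through $x_0$, $x_0\pm iy$, $x_1\pm iy$, $x_1$. On these paths $|g|\le CLe^{-a\Re v}$. On the vertical parts the denominator has modulus at least $1$ and $|\chi_l|\le Ce^{-L}$. On the horizontal parts the denominator has modulus at least $\frac12e^{L-al\Delta}$, while $\int e^{-a\Re v}|\chi_l||\mathrm dv|\le Ce^{-al\Delta}$. Each block thus contributes an error $\OO(Le^{-L})$.

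The blocks use at most
\[
(\Delta+2b+2)\sum_{l=1}^{l_*}\frac1{h_l}\le\frac{1+o(1)}{2\pi^2}\int_0^{L/a}(L-ax)\dd x=(1+o(1))\frac{L^2}{4\pi^2a}
\]
nodes. A unit interval meets at most two enlarged blocks, which gives the local bound.
\end{proof}

\begin{corollary}\label{cor:1d}
Let $F$ be holomorphic for $0<|\rho|<3$, $|\arg\rho|<2\pi$, with $|F(\rho)|\le|\rho|^a$. Let $\theta\in\{0,\frac12\}$ and $t_i=e^{-v_i}$. Then, uniformly for $0<\rho\le\frac12$,
\begin{equation}\label{eq:1d}
F(\rho)=\rho^\theta H_\theta(\rho)+\sum_ic_iJ_\theta(v_i)\frac{\rho^\theta t_i^{1-\theta}}{\rho+t_i}+\OO(L^2e^{-L}),
\end{equation}
where
\[
H_\theta(\rho)=\frac1{2\pi i}\int_{\substack{|\zeta|=1\\|\arg\zeta|<\pi}}\frac{\zeta^{-\theta}F(\zeta)}{\zeta-\rho}\dd\zeta,\qquad
J_\theta(v)=\frac{e^{i\pi\theta}F(e^{-v-i\pi})-e^{-i\pi\theta}F(e^{-v+i\pi})}{2\pi i}.
\]
\end{corollary}

\begin{proof}
Cauchy's formula for $\zeta^{-\theta}F(\zeta)$ on the slit unit disk gives
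\[
F(\rho)=\rho^\theta H_\theta(\rho)+\int_0^\infty J_\theta(v)\frac{\rho^\theta e^{-(1-\theta)v}}{\rho+e^{-v}}\dd v .
\]
We have $|J_\theta(v)|\le e^{-a\Re v}$ and $|\rho+e^{-v}|\ge(\rho+|e^{-v}|)\cos(\Im v/2)$, so Lemma \ref{lem:quad} applies.
\end{proof}

\section{Principles of LPs with shared poles}\label{sec:3}

Condition (A) is assumed throughout this section.

\subsection{Cut-off functions}\label{sec:3.1}
Let $N=\lceil2L\rceil$. Call a function $g$ on $\R^p$, depending on $L$, \emph{tame} if it is supported in a fixed ball and $|\partial^\nu g|\le C(CN)^{|\nu|}$ for $|\nu|\le N$. For every compact set and every neighborhood of it, there is a tame cut-off function that equals $1$ on the set and is supported in the neighborhood \cite[Theorem 1.4.2]{Hor1}. Products of tame functions are tame. By Cauchy's estimates, so is the product of a tame function and a function that is holomorphic and uniformly bounded in a fixed complex neighborhood of its support.

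\emph{On any fixed ball, a tame function is within $\OO(e^{-L})$ of a polynomial of degree $\OO(L)$.} Indeed, $|\hat g(\zeta)|\le C(C_1N/|\zeta|)^N$. The frequencies $|\zeta|>eC_1N$ therefore contribute $\OO(N^pe^{-N})$ to the inversion formula. For the other frequencies, $e^{i\zeta\cdot x}$ is within $e^{-N}$ of a Taylor polynomial of degree $\OO(N)$.

\subsection{LPs with separate poles}\label{sec:3.2}
A \emph{gauge} at $w_j$ is a real polynomial $\rho_j$ such that $\rho_j\ge c\prod_l|x-w_l|^2$ on $K$, and $\rho_j\asymp|x-w_j|^{\kappa_j}$ on $K$ near $w_j$. The \emph{standard gauges} are positive multiples of
\[
|x-w_j|^2\quad(\kappa_j=2),\qquad\ell_j(x-w_j)+M|x-w_j|^2\quad(\kappa_j=1),
\]
where the linear form $\ell_j$ is positive on $\Theta_j$ and $M$ is large. They vanish on $K$ only at $w_j$. A function of the form $p/(\rho_1\cdots\rho_s)^\nu$, where $p$ is a polynomial and $\deg p,\nu=\OO(L)$, is said to be \emph{of low degree}. Such functions play the part of the polynomial in \eqref{eq:LP}.

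\begin{proposition}\label{prop:LP}
Let $0<\beta_j<\alpha_j$, and let $T_j$ be the set of numbers $e^{-v_i}$ given by Lemma \ref{lem:quad} for $a=\beta_j/\kappa_j$. Let $\rho_j$ be gauges, all multiplied by one sufficiently large constant. Then there are functions $b_0$ and $b_{j,t}$ of low degree such that $|b_{j,t}|\le Ct^{-1/2}$ and
\begin{equation}\label{eq:sep}
f=b_0+\sum_{j=1}^s\sum_{t\in T_j}b_{j,t}\frac t{\rho_j+t}+\OO(L^2e^{-L})\qquad\text{on }K\setminus W.
\end{equation}
\end{proposition}

\begin{proof}
Fix $j$, write $\kappa=\kappa_j$, and put
\[
\Pi(x)=\prod_{l\ne j}|x-w_l|^2,\qquad\xi(x)=\Pi(x)\,\rho_j(x)^{-1/\kappa}(x-w_j).
\]
The map $\xi$ is bounded on $K\setminus W$. For $x\in K$ near $w_j$ it takes values in a compact set $\Xi$ of nonzero vectors with directions in $\Theta_j$. With $\langle\xi\rangle=(\sum\xi_i^2)^{1/2}$, define
\[
\widehat F(\rho;x,\xi)=F_j\big(\rho^{1/\kappa}\langle\xi\rangle/\Pi(x),\ \xi/\langle\xi\rangle\big),
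\]
so that $f(x)-A_j(x)=\widehat F(\rho_j(x);x,\xi(x))$ on $K$ near $w_j$. Multiplying $\rho_j$ by a large constant shrinks $\Xi$. After this normalization, (A) shows that $\widehat F$ is holomorphic and $\OO(|\rho|^{\beta_j/\kappa})$ for $0<|\rho|<3$, $|\arg\rho|<2\pi$ and $(x,\xi)$ in a complex neighborhood of $\{w_j\}\times\Xi$.

Take tame cut-off functions $\chi_j(x)$ and $\psi(\xi)$ whose product is supported in this neighborhood. We require that $\chi_j=1$ on a fixed ball about $w_j$, that $|\rho_j|<\frac12$ on the support of $\chi_j$, and that $\psi=1$ on $\Xi$. Extend $\Psi=\chi_j\psi\widehat F$ by zero to all real $(x,\xi)$, and apply Corollary \ref{cor:1d} in the variable $\rho$:
\begin{itemize}
\item if $\kappa=1$, to $\Psi$ with $\theta=0$;
\item if $\kappa=2$, to the part of $\Psi$ that is even in $\xi$ with $\theta=0$, and to the odd part with $\theta=\frac12$.
\end{itemize}
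The coefficients $H_\theta(\rho_j(x);x,\xi)$ and $J_\theta(v_i;x,\xi)$ are tame in $(x,\xi)$, uniformly in $i$. Replace them by polynomials of degree $\OO(L)$, keeping the parity in $\xi$ when $\kappa=2$. There are $\OO(L^2)$ terms and the kernels in \eqref{eq:1d} are at most $1$, so the total error remains $\OO(L^2e^{-L})$.

Now substitute $\xi=\xi(x)$. If $\kappa=1$, each polynomial becomes a function of low degree. If $\kappa=2$, the same is true of each even polynomial, and of $\rho_j^{1/2}$ times each odd one. This represents $\chi_j(f-A_j)$ in the form \eqref{eq:sep}.

What remains of $f$ is $(1-\sum\chi_j)f+\sum\chi_jA_j$. On $K$ it agrees with a tame function, so it is within $\OO(e^{-L})$ of a polynomial of degree $\OO(L)$.
\end{proof}

The denominators in \eqref{eq:sep} vanish on $W$. This is harmless, for the following reason.

\begin{lemma}\label{lem:reg}
Let $P,Q$ have degree at most $n$, with $n$ large. If $Q>0$ and $|f-P/Q|\le\epsilon$ on $K\setminus W$, then $E_n(f)\le\epsilon$.
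\end{lemma}

\begin{proof}
Let $I$ be a fixed polynomial that equals $f$ on $W$. By continuity, $Q\ge0$ and $|P-fQ|\le\epsilon Q$ on $K$. Hence
\[
\Big|\frac{P+\delta I}{Q+\delta}-f\Big|\le\epsilon+\frac{\delta|I-f|}{Q+\delta},
\]
and the last term tends to $0$ uniformly on $K$ as $\delta\to0^+$.
\end{proof}

\subsection{Sharing the poles}\label{sec:3.3}
We now use standard gauges. The next lemma replaces $k_1+\dots+k_s$ separate denominators by a single one. The new denominator matches the old ones only to finite order at the points $w_j$. For poles that are exponentially close to $W$, this is enough.

\begin{lemma}\label{lem:share}
Let $D,\gamma,k_1,\dots,k_s$ be positive integers and $n_j=\kappa_j(k_j+\gamma)$. Assume that
\begin{itemize}
\item[(i)] real polynomials of degree at most $D$ interpolate arbitrary real Taylor data of order less than $n_j$ at all the $w_j$ simultaneously;
\item[(ii)] some real polynomial $S$ of degree at most $D$ satisfies $S\asymp\prod_j|x-w_j|^{n_j}$ on $K$.
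\end{itemize}
Then there is a constant $C$ with the following property. For all sets $T_j'\subset(0,1]$ with $\#T'_j\le k_j$, there are a polynomial $Q>0$ on $K$ of degree at most $D$, and polynomials $P_{j,t}$ of degree at most $C$, such that
\[
\Big|\frac t{\rho_j+t}-\frac{P_{j,t}}{\rho_j^\gamma Q}\Big|\le Ct^\gamma\qquad\text{on }K\setminus W,\quad t\in T_j',\quad1\le j\le s .
\]
\end{lemma}

\begin{proof}
All constants in this proof are independent of the sets $T'_j$. The polynomials $q_j=\prod_{t\in T'_j}(\rho_j+t)$ have bounded coefficients, and $q_j\ge c\rho_j^{k_j}$ on $K$. By (i) there is a polynomial $Q_0$ of degree at most $D$, with bounded coefficients, such that $|Q_0-q_j|\le C|x-w_j|^{n_j}$ on $K$ for all $j$. Put $Q=Q_0+MS$. By (ii), for a fixed large $M$ we have $Q\ge q_j$ on $K$ in a fixed small ball about $w_j$, and $Q\ge1$ on the rest of $K$.

Fix polynomials $p_j$ with $p_j-\delta_{jl}=\OO(|x-w_l|^{n_l})$ for all $l$, and put $R_j=Q-p_jq_j$. Near $w_j$ we have $|R_j|\le C\rho_j^{k_j+\gamma}\le C\rho_j^\gamma Q$. Near $w_l$ with $l\ne j$ we have $|R_j|\le Q+C\rho_l^{k_l}\le CQ$. Since $\rho_j\ge c$ away from $w_j$, it follows that
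\[
|R_j|\le C\rho_j^\gamma Q\qquad\text{on }K .
\]
Define
\[
P_{j,t}=\frac t{\rho_j+t}\big[\rho_j^\gamma Q-(-t)^\gamma R_j\big]
=\frac t{\rho_j+t}\big[(\rho_j^\gamma-(-t)^\gamma)Q+(-t)^\gamma p_jq_j\big].
\]
Both terms in the last bracket are divisible by $\rho_j+t$, so $P_{j,t}$ is a polynomial. The error is at most $t^\gamma|R_j|/(\rho_j^\gamma Q)\le Ct^\gamma$.
\end{proof}

\subsection{The degree of a shared denominator}\label{sec:3.4}
Let $X$ be the blow-up of $\mathbb P^d$ at $W$, with hyperplane class $\mathsf H$ and exceptional divisors $\mathsf E_j$. By \eqref{eq:sesh}, the class $\sigma\mathsf H-\sum m_j\mathsf E_j$ is nef for $\sigma=1/\eps(W,m)$. It is ample for large $\sigma$, and hence for every $\sigma>1/\eps(W,m)$. The next lemma is a form of Demailly's relation between Seshadri constants and separation of jets \cite{Dem92}, \cite[Section 5.1]{Laz}.

\begin{lemma}\label{lem:jets}
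For every $\sigma>1/\eps(W,m)$ and every positive integer $\gamma$, the hypotheses of Lemma \ref{lem:share} hold for some $D,k_1,\dots,k_s$ with $Dm_j<\sigma\kappa_jk_j$ for all $j$.
\end{lemma}

\begin{proof}
Ampleness is an open condition. So there are positive integers $D_0,l_j$ with $D_0m_j<\sigma l_j$ such that $\mathsf A=D_0\mathsf H-\sum l_j\mathsf E_j$ is ample. By Serre's theorems, for large $k$ the bundle $k\mathsf A$ is globally generated and $H^1(X,2k\mathsf A)=0$. Put $D=2kD_0$, $n_j=2kl_j$ and $k_j=n_j/\kappa_j-\gamma$. The required inequalities hold for large $k$.

The vanishing says that $H^1(\mathbb P^d,\mathcal I(D))=0$, where $\mathcal I$ is the ideal of functions vanishing to order $n_j$ at each $w_j$. This gives (i) for complex polynomials, and we take real parts.

The sections of $k\mathsf A$ are the polynomials of degree at most $kD_0$ that vanish to order $kl_j$ at each $w_j$. Since $W$ is real, this space has a real basis $\{G_i\}$. By global generation, the $G_i$ have no common zero outside $W$, and their homogeneous parts of degree $kl_j$ at $w_j$ have no nontrivial common zero. Hence $S=\sum G_i^2$ satisfies (ii).
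\end{proof}

\section{Counting the poles near a branch point}\label{sec:4}

The argument of this section combines duality with Newman's integral estimate for Blaschke products \cite{Newman}, as is usual for lower bounds in one variable (cf.\ \cite{Vya,And}). We need a version that is local and that records the scale at which the poles lie.

\begin{lemma}\label{lem:count}
Fix $\alpha,\lambda,a,C_0>0$ and $0<u_0<v\le1$, and let $L=\lambda\sqrt n$. Assume the following.
\begin{itemize}
\item[(i)] The restrictions of $\phi$ to $[0,a]$ and $[-a,0]$ extend to functions $\phi_+$ and $\phi_-$ that are holomorphic in the right and left halves of the disk $|t|<a$, continuous on their closures, and bounded by $C_0$. For each sign there is a constant $\zeta$ with $|\zeta|=1$ such that
\[
J(y)=\Re\big[\zeta\,(\phi_+-\phi_-)(\pm iy)\big]
\]
is nonnegative on $[0,a]$, and at least $y^\alpha/C_0$ for $C_0e^{-vL/\alpha}\le y\le a$.
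\item[(ii)] The functions $p,q$ are holomorphic and bounded by $e^{C_0n}$ for $|t|\le12a$. On $[-a,a]$ we have $q\ne0$, $\max|q|=1$ and $|\phi-p/q|\le e^{-L}$.
\end{itemize}
Then, for $u_0\le u\le v$, the number of zeros of $q$ in $|t|\le e^{-uL/\alpha}$ is at least
\[
\frac{(1-u)^2-(1-v)^2}{\pi^2\alpha}\,L^2-\OO(L\log L).
\]
The error term depends only on the fixed constants.
\end{lemma}

\begin{proof}
It suffices to find half of these zeros in the upper half-plane, since we may replace $t$ by $-t$. Apply Jensen's formula and the minimum modulus theorem \cite[Chapter I, Theorem 11]{Levin} at a point of $[-a,a]$ where $|q|=1$. They show that $q$ has $\OO(n)$ zeros in $|t|<a$, and that $|q|\ge e^{-Cn}$ on some circle $|t|=a'\in(a/2,a)$.

Let $t_k$ be the zeros of $q$ in the upper half of the disk $|t|<a$. For $0<\sigma<1$ put
\[
B(t)=\prod_k\frac{t-t_k}{t-\bar t_k},\qquad
\Pi(t)=B(t)\,\overline{B(-\bar t)}\ \frac{i\sigma}{(t+i\sigma)^2}\,(1-int)^{-n}.
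\]
Integrate $(\phi_\pm-p/q)\Pi$ around the two upper quarters of the disk $|t|<a'$, and add. The real segment contributes at most $\pi e^{-L}$. The arcs contribute $\OO(e^{Cn}(na')^{-n})=\OO(e^{-L})$. On the imaginary axis the terms with $p/q$ cancel. Therefore
\[
\int_0^{a'}J(y)\,|B(iy)|^2\frac{\sigma}{(y+\sigma)^2}(1+ny)^{-n}\dd y\le Ce^{-L}.
\]
Let $\sigma_1=n^{-1}e^{-uL/\alpha}$ and $eC_0e^{-vL/\alpha}\le\sigma\le\sigma_1$. (If there is no such $\sigma$, the assertion is trivial.) Keeping only the range $\sigma/e\le y\le\sigma$ and using the concavity of the logarithm, we get
\[
\int_{\sigma/e}^\sigma2\log|B(iy)|\frac{\mathrm dy}y\le-L+\alpha\log\frac1\sigma+C .
\]
Sum over the admissible $\sigma=\sigma_1e^{-l}$, $l=0,1,\dots$. Since $|B(iy)|\le1$,
\begin{equation}\label{eq:Bl}
\int_0^{\sigma_1}\log\frac1{|B(iy)|}\frac{\mathrm dy}y\ge\frac{(1-u)^2-(1-v)^2}{4\alpha}L^2-\OO(L\log L).
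\end{equation}
On the other hand, the zero $t_k$ contributes to the left side at most
\[
\int_0^{\sigma_1}\log\frac{y+|t_k|}{\big|y-|t_k|\big|}\frac{\mathrm dy}y\le\int_0^\infty\log\frac{y+1}{|y-1|}\frac{\mathrm dy}y=\frac{\pi^2}2 .
\]
If $|t_k|>n\sigma_1$, it contributes only $\OO(1/n)$, so all such zeros together contribute $\OO(1)$. Comparison with \eqref{eq:Bl} completes the proof.
\end{proof}

We shall use the Bernstein--Walsh inequality in the following form. Let $Y$ be $\C^d$ or an irreducible algebraic curve. Let $Y_0,Y_1\subset Y$ be compact, where $Y_0$ contains a ball of $\R^d$ or a nondegenerate arc, respectively. Then all polynomials $P$ satisfy
\begin{equation}\label{eq:BW}
\max_{Y_1}|P|\le C^{\deg P}\max_{Y_0}|P| .
\end{equation}
For curves, see \cite{Sad}.

From now until the end of Section \ref{sec:5}, fix $0<\lambda<\lambda_+(f)$ and put $L=\lambda\sqrt n$. We let $n\to\infty$ through a sequence for which there are admissible $P_n,Q_n$ of degree at most $n$ with $\|f-P_n/Q_n\|_{C(K)}\le e^{-L}$. Suppose that $\Gamma$ is a nonconstant holomorphic map from a disk about $0$ into an algebraic curve, and that it maps the real diameter into $K$. By \eqref{eq:BW}, after a normalization, $p=P_n\circ\Gamma$ and $q=Q_n\circ\Gamma$ satisfy (ii) with $\phi=f\circ\Gamma$ and small $a$. For lines parametrized by arc length, the constant $C_0$ is uniform.

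\begin{corollary}\label{cor:lines}
Assume \textup{(A)}. Let $\omega\in\Theta_j$ be a direction in which the jump behaves as in \textup{(B)}. If $\kappa_j=2$, assume the same for $-\omega$. Then for $0<u<1$ the polynomial $t\mapsto Q_n(w_j+t\omega)$ has at least $((1-u)^2-o(1))\,m_jL^2/\pi^2$ zeros in $|t|\le e^{-uL/\alpha_j}$.
\end{corollary}

\begin{proof}
If $\kappa_j=2$, apply Lemma \ref{lem:count} with $v=1$ to $\Gamma(t)=w_j+t\omega$. If $\kappa_j=1$, apply it with $v=1$ and exponent $2\alpha_j$ to $\Gamma(t)=w_j+t^2\omega$, and halve the number of zeros. In both cases $\phi_+-\phi_-$ on the imaginary axis is, up to sign, a jump from (B), so (i) holds for small $a$.
\end{proof}

\section{Lower bounds for the degree of the denominator}\label{sec:5}

\subsection{Hypersurfaces}
The zeros found in Section \ref{sec:4} are near $W$ but not on it. To obtain polynomials that vanish on $W$ itself, we pass to a plurisubharmonic limit. We then use $L^2$ estimates, in the way introduced in transcendence theory by Bombieri and Waldschmidt \cite{Bom,Wald}.

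\begin{proposition}\label{prop:wald}
Under \textup{(A)} and \textup{(B)} we have $\lambda^2\,\ww(W,m)\le\pi^2$.
\end{proposition}

\begin{proof}
Fix $0<\vartheta<1$ and put $\nu_j=\vartheta m_j\lambda^2/\pi^2$. By Corollary \ref{cor:lines}, there is a sequence $\delta_n\to0$ with the following property. For each $\omega\in U_j$ and all large $n$, the polynomial $Q_n(w_j+t\omega)$ has at least $\nu_jn$ zeros in $|t|\le\delta_n$. For fixed $n$ this is a closed condition on $\omega$, since $Q_n(w_j)\ne0$. By Baire's theorem it holds, for all large $n$ simultaneously, on a spherical cap $U_j'\subset U_j$.

Normalize $Q_n$ so that $\max|Q_n|=1$ on a fixed complex ball containing the unit balls about all the $w_j$. Fix $0<\varrho<\frac12$. The Schwarz lemma gives, for large $n$,
\[
|Q_n(w_j+t\omega)|\le(2\varrho)^{\nu_jn},\qquad0\le t\le\varrho,\quad\omega\in U_j' .
\]
Apply \eqref{eq:BW} to $z\mapsto Q_n(w_j+\varrho z)$. It gives $|Q_n|\le C^n\varrho^{\nu_jn}$ on the complex ball $|z-w_j|\le\varrho$, with $C$ independent of $\varrho$.

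The plurisubharmonic functions $n^{-1}\log|Q_n|$ are at most $\log^+|z|+C$ and have maximum $0$ on a fixed ball. A subsequence therefore converges in $L^1_{\rm loc}$ to a plurisubharmonic function $V\not\equiv-\infty$, and
\[
V(z)\le\log^+|z|+C\quad\text{on }\C^d,\qquad V(z)\le\nu_j\log|z-w_j|+C\quad\text{near }w_j .
\]
By the H\"ormander--Bombieri theorem \cite[Section 4.4]{Hor2}, for each $k>0$ there is an entire function $G\not\equiv0$ with
\[
\int_{\C^d}|G|^2e^{-2kV}(1+|z|^2)^{-3d}<\infty .
\]
The two bounds on $V$ force $G$ to be a polynomial with $\deg G\le k+2d$ and $\ord_{w_j}G\ge k\nu_j-d$. Letting $k\to\infty$ gives $\ww(W,m)\le\pi^2/(\vartheta\lambda^2)$. Finally let $\vartheta\to1$.
\end{proof}

\subsection{Real curves}
In the rest of this section $f$ has cone points of order $\alpha$.

\begin{proposition}\label{prop:real}
If $s_1$ points of $W$ are nonsingular points of a real irreducible curve $\CC$, then $\lambda^2s_1\le\pi^2\alpha\deg\CC$.
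\end{proposition}

\begin{proof}
Near such a point, $\CC$ has a regular parametrization $\Gamma$ that is real for real $t$. By \eqref{eq:cone}, $f(\Gamma(t))=A(t)+g(t)|t|^\alpha$ with $A,g$ analytic and $g(0)\ne0$. The jump at $\pm iy$ is $\pm2i\sin(\pi\alpha/2)g(\pm iy)y^\alpha$. Lemma \ref{lem:count} with $v=1$ then gives $((1-u)^2-o(1))L^2/(\pi^2\alpha)$ zeros of $Q_n$ on $\CC$ near each of the $s_1$ points. Since $Q_n\ne0$ on $K$, it does not vanish identically on $\CC$. By B\'ezout's theorem it has at most $n\deg\CC$ zeros there. Let $n\to\infty$ and then $u\to0$.
\end{proof}

\subsection{Complex curves}
The Seshadri constant involves all complex curves. These may have no real points near $W$ other than the $w_j$, and $Q_n$ need not have any zeros on them. We therefore study the maximum of $|Q_n|$ over a thin tube around the curve. The maximum principle will show that this controls $Q_n$ on a real line segment much longer than the radius of the tube.

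\begin{proposition}\label{prop:complex}
Every irreducible algebraic curve $\CC\subset\C^d$ satisfies
\[
\lambda^2\sum_j\mult_{w_j}\CC\le\frac{768}{13}\,\pi^2\alpha\deg\CC .
\]
\end{proposition}

\begin{proof}
Write $Q=Q_n$, $Q^*(z)=\overline{Q(\bar z)}$ and $\delta=e^{-L/(2\alpha)}$. Define
\[
\Phi(z)=\max_{h\in\C^d,\ |h|\le\delta}\ \max\big\{\log|Q(z+h)|,\ \log|Q^*(z+h)|\big\}.
\]
This function is continuous and plurisubharmonic, and it grows at most like $n\log|z|$. Its pull-back to the normalization of $\CC$ therefore has total Riesz mass at most $n\deg\CC$.

Parametrize the branches of $\CC$ at the points of $W$ by disjoint coordinate disks on the normalization. Consider one branch,
\[
\Gamma(t)=w+t^\mu\xi+\OO(t^{\mu+1}),\qquad|t|\le1,\quad w\in W,\quad\xi\in\C^d\setminus\{0\}.
\]
Let $\nu$ be the Riesz mass of $\Phi\circ\Gamma$ in $|t|<1$. The multiplicities $\mu$ of the branches at $w$ add up to $\mult_w\CC$. So it suffices to prove
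\begin{equation}\label{eq:mass}
\nu\ge\mu\,\frac{13}{768}\,\frac{L^2}{\pi^2\alpha}-o(L^2).
\end{equation}
Put $N=\max_{|t|\le1}\Phi(\Gamma(t))$. Let $x_0$ maximize $|Q|$ on the real ball $|x-w|\le\delta/4$. We estimate $N-\log|Q(x_0)|$ from both sides.

\smallskip
\emph{Step 1: an upper bound for $N$.} Apply \eqref{eq:BW} on $\CC$ to the translates of $Q$ and $Q^*$. It shows that $\Phi\circ\Gamma\ge N-Cn$ at some point of $|t|\le\frac12$. The Poisson kernel of that point is at least $\frac13$, so the mean of $\Phi\circ\Gamma$ over $|t|=1$ is at least $N-Cn$, with a new $C$.

On the circle $|t|=\delta^{1/\mu}$ we have $|\Gamma(t)-w|\le C\delta$. By \eqref{eq:BW} in $\C^d$, rescaled by $\delta$, we get $\Phi\circ\Gamma\le\log|Q(x_0)|+Cn$ on this circle. The means over the two circles differ by at most $\nu\log\delta^{-1/\mu}$. Hence
\begin{equation}\label{eq:up}
N\le\log|Q(x_0)|+\frac\nu\mu\,\frac L{2\alpha}+Cn .
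\end{equation}

\smallskip
\emph{Step 2: a real segment.} The map $Z(t)=t^{1-\mu}\Gamma'(t)/\mu$ is holomorphic, and $Z(0)=\xi$. For $|t|=\frac12$ and small complex $\epsilon$,
\[
\Gamma(t)+\epsilon Z(t)=\Gamma\big(t+\epsilon t^{1-\mu}/\mu\big)+\OO(|\epsilon|^2).
\]
So if $|\epsilon|\le c\sqrt\delta$ and $|h|\le\delta/2$, the analytic disk $t\mapsto\Gamma(t)+\epsilon Z(t)+h$, $|t|\le\frac12$, has its boundary within distance $\delta$ of the branch. Its center is $w+\epsilon\xi+h$. By the maximum principle, $|Q|$ and $|Q^*|$ are at most $e^N$ at this center. The bound for $Q^*$ says that $|Q|\le e^N$ at the conjugate point.

It follows that $|Q(x_0+\epsilon_1\xi+\epsilon_2\bar\xi)|\le e^N$ on the two bidisks with radii $(c\sqrt\delta,c\delta)$ and $(c\delta,c\sqrt\delta)$. The logarithm of the maximum modulus on a bidisk is a convex function of the logarithms of the radii. So the same bound holds for the radii $(c\delta^{3/4},c\delta^{3/4})$. The complex span of $\xi$ and $\bar\xi$ contains a real unit vector $\omega$, and we obtain
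\begin{equation}\label{eq:seg}
\log|Q(x_0+t\omega)|\le N\qquad\text{for }t\in\C,\ |t|\le c\delta^{3/4}.
\end{equation}

\smallskip
\emph{Step 3: a lower bound for $N$.} Let $h_w$ be the function $h_j$ in \eqref{eq:cone} that belongs to $w$. We have $|h_w(x_0+t\omega)-h_w(w+t\omega)|\le C\delta(|t|+\delta)$. By Rouch\'e's theorem, $h_w(x_0+t\omega)$ has exactly two zeros in a fixed small disk, and they are $\OO(\delta)$. Since $h_w\ge0$ at real points, they have the form $t_0\pm ib$ with $t_0,b$ real. Hence
\[
f\big(x_0+(t_0+t)\omega\big)=A(t)+g(t)\,(t^2+b^2)^{\alpha/2},
\]
where $A$ and $g$ are holomorphic and bounded in a fixed disk. If this disk is small, $g$ is uniformly close there to a nonzero constant. The jump at $\pm iy$ is $\pm2i\sin(\pi\alpha/2)g(\pm iy)(y^2-b^2)_+^{\alpha/2}$.

Thus Lemma \ref{lem:count} applies with $v=\frac12$ and with constants independent of $n$. For $\frac38\le u\le\frac12$ it shows that $Q(x_0+t\omega)$ has at least
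\[
\frac{(1-u)^2-\frac14}{\pi^2\alpha}\,L^2-\OO(L\log L)
\]
zeros in $|t|\le Ce^{-uL/\alpha}$. Since $\delta^{3/4}=e^{-3L/(8\alpha)}$, Jensen's formula and \eqref{eq:seg} give
\[
N-\log|Q(x_0)|\ge\frac{L^3}{\pi^2\alpha^2}\int_{3/8}^{1/2}\Big[(1-u)^2-\frac14\Big]\mathrm du-o(L^3)=\frac{13}{1536}\,\frac{L^3}{\pi^2\alpha^2}-o(L^3).
\]
As $n=\OO(L^2)$, comparison with \eqref{eq:up} proves \eqref{eq:mass}.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:general}}\label{sec:6}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The second assertion is Proposition \ref{prop:wald}. For the first, fix $\sigma>1/\eps(W,m)$ and $0<\eta<1$. Apply Proposition \ref{prop:LP} with standard gauges and $\beta_j=\alpha_j/(1+\eta)$. Then
\[
\#T_j\le(1+\eta+o(1))\frac{m_jL^2}{\pi^2\kappa_j}.
\]
Choose an integer $\gamma$ with $(\gamma-\frac12)\eta\ge1$, and take $D$ and $k_j$ from Lemma \ref{lem:jets}.

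The terms of \eqref{eq:sep} with $t>e^{-\eta L}$ are left unchanged. By Lemma \ref{lem:quad} there are at most $C\eta L^2$ of them, with $C$ independent of $\eta$, and their denominators $\rho_j+t$ are quadratic.

Divide the other terms into $\max_j\lceil\#T_j/k_j\rceil$ groups, each containing at most $k_j$ terms for every $j$. Apply Lemma \ref{lem:share} to each group. Each term changes by at most $Ct^{\gamma-1/2}\le Ce^{-L}$, so the total error remains $\OO(L^2e^{-L})$.

Each group now has one denominator of degree at most $D$, apart from a power $\OO(L)$ of $\rho_1\cdots\rho_s$ that is common to all terms. The sum is therefore a quotient $P/Q$, with $Q>0$ on $K\setminus W$, of degree at most
\[
D\max_j\Big\lceil\frac{\#T_j}{k_j}\Big\rceil+C\eta L^2+\OO(L)\le\Big(\frac{(1+\eta)\sigma}{\pi^2}+C\eta+o(1)\Big)L^2 .
\]
Apply Lemma \ref{lem:reg}, and let $\eta\to0$ and $\sigma\to1/\eps(W,m)$.
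\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Cone points satisfy (A) and (B) with $\kappa_j=2$ and $m_j=1/\alpha$. So Theorem \ref{thm:general} gives the first inequality in \eqref{eq:main}. The last follows from Proposition \ref{prop:complex}, since $768/13<64$.

Put $\tau=\pi^2\alpha/\lambda_+(f)^2$, and let $\ww(W)$ be the Waldschmidt constant with unit weights. Propositions \ref{prop:wald} and \ref{prop:real} say that
\begin{equation}\label{eq:two}
\ww(W)\le\tau,\qquad s_1\le\tau\deg\CC,
\end{equation}
the latter for every real irreducible curve $\CC$ with $s_1$ nonsingular points in $W$. The second inequality settles case (b).

For case (a), intersect the strict transform of a hypersurface $\{G=0\}$ with the $(d-1)$st power of the nef class $\mathsf H-\eps(W)\sum\mathsf E_j$. This gives
\begin{equation}\label{eq:nef}
\deg G\ge\eps(W)^{d-1}\sum_j\ord_{w_j}G .
\end{equation}
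If $\eps(W)=s^{-1/d}$, then $\tau\ge\ww(W)\ge s\,\eps(W)^{d-1}=1/\eps(W)$, which proves \eqref{eq:exact}.

Now let $d=2$ and $\tau'>\tau$. Let $\CC$ be an irreducible curve of degree $D$ with multiplicities $\mu_j$ at $w_j$. Put $S=\sum\mu_j$, and let $s_1$ be the number of $j$ with $\mu_j=1$. The factor $\sqrt2$ follows once we show that
\[
S\le2\tau'D .
\]
Intersecting $\CC$ with a polar curve gives $\sum\mu_j(\mu_j-1)\le D^2$. Hence
\begin{equation}\label{eq:genus}
S\le s_1+D^2,\qquad\sum\mu_j^2\le S+D^2 .
\end{equation}

Suppose first that $D\le\tau'$. If $\CC$ is real, then $S\le\tau D+D^2$ by \eqref{eq:two} and \eqref{eq:genus}. If not, intersecting $\CC$ with its conjugate gives $S\le\sum\mu_j^2\le D^2$. In both cases $S\le2\tau'D$.

Suppose next that $D>\tau'$. By \eqref{eq:two} there are $k>0$ and $G\not\equiv0$ with $\deg G\le\tau'k$ and $\ord_{w_j}G\ge k$ for all $j$. Let $bk$ be the multiplicity of $\CC$ as a component of $\{G=0\}$. Then $0\le b\le\tau'/D<1$. B\'ezout's theorem for $\CC$ and the remaining components gives
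\[
(\tau'-bD)D\ge\sum_j\mu_j(1-b\mu_j)_+ .
\]
If $b\le\frac12$, the right side is at least $S-b(S+D^2)$. So $\tau'D\ge(1-b)S\ge S/2$. If $b>\frac12$, we use instead that the right side is at least $(1-b)s_1$. So
\[
s_1\le D^2-\frac{D^2-\tau'D}{1-b}\le2\tau'D-D^2,
\]
and \eqref{eq:genus} again gives $S\le2\tau'D$. The optimality of $\sqrt2$ is shown in Example \ref{ex:sharp}.
\end{proof}

\begin{example}\label{ex:sharp}
For $k\ge3$ consider the curve $t\mapsto(t^k,(1-t)^k)$, a rational Harnack curve (cf.\ \cite{KO}). If $t\ne t'$ have the same image, then $|t|=|t'|$ and $|1-t|=|1-t'|$. So $t'=\bar t$, and the image is a real point. This happens exactly when $t$ is the apex of a triangle on the base $[0,1]$ whose angles are multiples of $\pi/k$.

The curve therefore has degree $k$ and a set $W$ of $(k-1)(k-2)/2$ real double points. The slopes there are $-((1-t)/t)^{k-1}$ and its conjugate, and they are not real. Hence
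\[
\eps(W)\le\frac k{(k-1)(k-2)},
\]
and a real equation $G$ of the curve has a definite Hessian at each point of $W$. Let $K$ be a union of small disjoint closed disks about these points, on which $|G|\le\frac12$ and $G$ has no other zeros. Then $f=|G|^{\alpha/2}$ has cone points of order $\alpha$.

Corollary \ref{cor:1d}, with $\theta=0$ and $a=\alpha/2$, writes $f$ as
\[
H_0(|G|)+\sum_{i=1}^Nc_i'\frac{t_i}{|G|+t_i}+\OO(L^2e^{-L}),\qquad N\le(1+o(1))\frac{L^2}{2\pi^2\alpha},\quad c_i'=\OO(1).
\]
Let $\varsigma=\pm1$ be the sign of $G$ on each disk. Both $H_0(\varsigma G)$ and $\varsigma$ are analytic near $K$. By Section \ref{sec:3.1} they are within $\OO(e^{-L})$ of polynomials of degree $\OO(L)$; let $V$ be the one for $\varsigma$. If a univariate polynomial $q$ has nonnegative coefficients, with even and odd parts $q_{\rm e}$ and $q_{\rm o}$, then
\[
q_{\rm e}(G)+Vq_{\rm o}(G)=q(|G|)\big(1+\OO(e^{-L})\big)\qquad\text{on }K .
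\]
Use this for $q(\rho)=\prod_i(\rho+t_i)$ and for each $q(\rho)/(\rho+t_i)$. We obtain a rational approximant of degree $kN+\OO(L)$ with error $\OO(L^2e^{-L})$. Thus
\[
\lambda_-(f)^2\ge\frac{2\pi^2\alpha}k\ge\frac{2(k-1)(k-2)}{k^2}\,\pi^2\alpha\,\eps(W).
\]
The factor on the right tends to $2$ as $k\to\infty$.
\end{example}

\begin{proof}[Proof of Corollary \ref{cor:generic}]
A proper algebraic subset of $(\C^d)^s$ meets $(\R^d)^s$ in a null set. So it suffices to know that $\eps(W)=s^{-1/d}$ outside a countable union of such subsets.

Let $s=k^d$. The grid $\{1,\dots,k\}^d$ is the common zero set of $d$ polynomials of degree $k$. One of them does not vanish on a given curve, so the grid has $\eps\ge1/k$ by B\'ezout's theorem. Nefness of one member of a family implies nefness of the very general member \cite[Proposition 1.4.14]{Laz}, and the claim follows.

Let $d=2$ and $s\ge10$. The theorem of \cite{OAI} states that for very general $W$ every plane curve $\CC$ satisfies $\sum_j\mult_{w_j}\CC<\sqrt s\,\deg\CC$. This is the required bound.
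\end{proof}

\begin{remark}
Both $1/\eps(W)$ and $\ww(W)$ increase with $W$. Comparing $s$ with the neighboring $d$th powers gives, for all $d$ and $s$ and almost every $W$,
\[
\pi\sqrt{\alpha/\lceil s^{1/d}\rceil}\le\lambda_-(f)\le\lambda_+(f)\le\pi\sqrt{\alpha/\lfloor s^{1/d}\rfloor}.
\]
This does not use \cite{OAI}.
\end{remark}

\begin{remark}
Example \ref{ex:sharp} shows that \eqref{eq:exact} fails for some special configurations. We have not proved that $\lambda_-=\lambda_+$ for every configuration, and we do not know the best constant in \eqref{eq:main} for $d\ge3$.
\end{remark}

\section{Applications to conformal mappings of polygons}\label{sec:7}

Let $K\subset\R^2=\C$ be a convex polygon with vertices $w_j$ and interior angles $\varphi_j\pi$, numbered so that $\varphi_1\ge\varphi_2\ge\dots\ge\varphi_s$. Let $f$ be a conformal map of its interior onto the unit disk, regarded as a function of $(x_1,x_2)$. By Schwarz reflection, $f$ is analytic in a neighborhood of $K\setminus W$. Near $w_j$,
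\[
f(z)=\Lambda_j\big((z-w_j)^{1/\varphi_j}\big),
\]
where $\Lambda_j$ is holomorphic near $0$ and $\Lambda_j'(0)\ne0$. So (A) holds with $\kappa_j=1$, $\alpha_j=1/\varphi_j$ and $m_j=\varphi_j/4$. If $1/\varphi_j\notin\N$, the jump behaves as in (B) in every direction of $\Theta_j$.

\begin{theorem}\label{thm:conf}
\textup{(i)} For $s\ge9$ and almost every convex $s$-gon,
\[
2\pi s^{-1/4}\le\lambda_-(f)\le\lambda_+(f)\le2\pi s^{-1/4}(1-2/s)^{-1/2}.
\]
\textup{(ii)} Let $K$ be a triangle, a convex quadrilateral or a regular polygon, and suppose that $1/\varphi_1,1/\varphi_2\notin\N$. Then
\[
E_n(f)=\exp\Big(-(2\pi+o(1))\sqrt{\frac n{\varphi_1+\varphi_2}}\Big).
\]
\end{theorem}

\begin{proof}
(i) For almost every polygon, $\eps(W)=s^{-1/2}$ and no $1/\varphi_j$ is an integer. Since $m_j<\frac14$, we have $\eps(W,m)\ge4s^{-1/2}$. By \eqref{eq:nef},
\[
\ww(W,m)\ge s^{-1/2}\sum_jm_j=\frac{s-2}{4\sqrt s}.
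\]
Now apply Theorem \ref{thm:general}.

(ii) The chord from $w_1$ to $w_2$ lies in $K$. On the line containing it, $Q_n$ has at most $n$ zeros. Corollary \ref{cor:lines}, applied at both ends of the chord, gives $\lambda_+(f)^2(m_1+m_2)\le\pi^2$. It remains to attain this rate.

If $s\le4$, then $W$ is the intersection of the conics through it. So an irreducible curve of degree $D$ has multiplicities with $\sum\mu_j\le2D$. Since also $\mu_1\le D$,
\[
\sum_jm_j\mu_j\le(m_1-m_2)\mu_1+m_2\sum_j\mu_j\le(m_1+m_2)D .
\]
Thus $\eps(W,m)\ge1/(m_1+m_2)$, and Theorem \ref{thm:general} applies.

If $K$ is regular, we may assume that it is inscribed in the unit circle. Then $\rho=1-x_1^2-x_2^2$ is a gauge at every vertex. Use it in Proposition \ref{prop:LP} with all $\beta_j$ equal to some $\beta<1/\varphi_1$. All vertices then have the same denominators $\rho+t$, and the degree of \eqref{eq:sep} is at most $2(1+o(1))L^2/(4\pi^2\beta)$. Apply Lemma \ref{lem:reg} and let $\beta\to1/\varphi_1$.
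\end{proof}

In case (ii) only the two widest corners affect the rate. For the regular $s$-gon with $s\ge5$ the exponent is $\pi\sqrt{2s/(s-2)}$, which stays above $\pi\sqrt2$ however many corners there are. The clustered poles then lie on concentric circles that shrink to the circumcircle.

For comparison, suppose that no $1/\varphi_j$ is an integer, and that $P_n$ and $Q_n$ are polynomials in $z$ alone, as in \eqref{eq:LP}. Then the zeros given by Corollary \ref{cor:lines} at different vertices are distinct zeros of one univariate polynomial. The exponent is therefore at most $\pi(\sum m_j)^{-1/2}=2\pi/\sqrt{s-2}$. Sharing the poles improves this by a factor of about $s^{1/4}$ for a typical polygon, and by a factor of order $s^{1/2}$ for a regular one. This gain is measured in total degree, not in the number of coefficients, and the bivariate approximants are in general not holomorphic.

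\end{document}
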